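# Anisotropic KPZ fluctuations from general initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the anisotropic KPZ predictions, up to powers of the logarithm, for the Borodin–Ferrari growth model started from general smooth profiles. At scale $n$, the height stays within $(\log n)^C$ of the solution of the Hamilton–Jacobi equation, as long as that solution is smooth along the backward characteristic. The previous bound for general data was $o(n)$. On the torus we also prove local equilibrium in total variation on windows of polynomial size, around most space-time points. This gives Gaussian free field fluctuations in these windows and a logarithmic lower bound on the variance. Finally, we show that the stationary process has dynamic exponent $z=2$.

## 1. Introduction

### 1.1 The model

Let $e_1,e_2$ be the standard basis, $e_3=e_1+e_2$, and $|\cdot|$ the supremum norm. A *height function* is a map $h:\mathbb Z^2\to\mathbb Z$ with $h(x+e_j)-h(x)\in\{0,1\}$ for $j=1,2,3$. The edge $(x,x+e_3)$ carries a *particle* if its increment is $0$. Particles on adjacent diagonal lines interlace.

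In the Borodin–Ferrari dynamics [BF, T1], each particle jumps at rate one to each position ahead of it that respects the interlacing. Equivalently, each site $z$ has a rate-one Poisson clock, and when it rings,
$$h(z-ke_3)\leftarrow\max\big\{h(z-ke_3),\ \min(h(z+e_1),h(z+e_2))-k\big\},\qquad k\ge0. \tag{1}$$
This rule is monotone and raises each height by at most one. A *trajectory* is a right-continuous nondecreasing family $(h_t)$ of height functions that changes only at rings, and then according to (1).

In the *$n$-periodic model*, the clocks and the gradients are $n$-periodic, and there is at least one particle. On $\mathbb Z^2$, the process is the increasing limit of the processes using finitely many clocks; see [LeT], where the height is $-h(-x)$. When finite, this limit is a trajectory, because (1) passes to increasing limits of integers.

The hydrodynamic equation is
$$\partial_tu=v(\nabla u),\qquad v(\rho)=\frac{\sin\pi\rho_1\,\sin\pi\rho_2}{\pi\sin\pi(\rho_1+\rho_2)}, \tag{2}$$
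for slopes in $\triangle=\{\rho_1,\rho_2>0,\ \rho_1+\rho_2<1\}$. We write $u_n(x,t)=nu(x/n,t/n)$. The ergodic lozenge-tiling Gibbs measure of slope $\rho$ is denoted by $\mu_\rho$. Its height function converges to a Gaussian free field [K2].

### 1.2 Previous results

Since $\det D^2v<0$, Wolf's conjecture [Wo] places the model in the anisotropic KPZ (AKPZ) class. The predictions are logarithmic fluctuations, Gaussian free field correlations in space, and dynamic exponent $z=2$; see the survey [T2]. To my knowledge, the best previous results are the following.

- **Integrable initial data.** Borodin and Ferrari [BF] proved logarithmic Gaussian fluctuations and local convergence to $\mu_\rho$ for the packed initial condition. This and its extensions rely on exact formulas for the law at time $t$.
- **Stationary initial data.** Toninelli [T1] proved that $\mu_\rho$ is stationary, and Chhita and Ferrari [CF] identified the speed. Stationary fluctuations are $O(\sqrt{\log t})$ [T1, CFT]. For the Gates–Westcott model, see Prähofer and Spohn [PS] and Lerouvillois [L].
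- **General initial data.** Only the law of large numbers $h=u_n+o(n)$ was known. It is due to Legras and Toninelli [LeT] and Lerouvillois and Toninelli [LT] for this model, to Zhang [Z] for domino shuffling, and to Lerouvillois [L] for the Gates–Westcott model.
- **The dynamic exponent.** Cannizzaro, Erhard and Toninelli [CET] proved logarithmic superdiffusivity for the stationary AKPZ *equation*. The diffusivity of the discrete models is listed as unknown in [CT].

### 1.3 Results

**Theorem 1.** Fix a compact set $\mathcal K\subset\triangle$ and $T,M>0$. There is $C$ such that the following holds for large $n$. Let $u$ be a $C^2$ solution of (2) on $\mathbb R^2\times[0,T]$ such that $\nabla u$ is $\mathbb Z^2$-periodic, $\nabla u\in\mathcal K$ and $|D_x^2u|\le M$. Start the $n$-periodic model from any $h_0$ with $|h_0-u_n(\cdot,0)|\le\log n$.

(a) With probability at least $1-e^{-(\log n)^2}$,
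$$\sup_{x\in\mathbb Z^2,\ t\le nT}|h_t(x)-u_n(x,t)|\le(\log n)^C.$$

(b) For all but a fraction $o(1)$ of the points $(x,t)\in(\mathbb Z/n\mathbb Z)^2\times[0,nT]$, the law of the gradients of $h_t$ in the box of radius $n^{1/40}$ around $x$ is within $o(1)$, in total variation, of their law under $\mu_{\nabla u(x/n,t/n)}$.

(c) We have $\operatorname{Var}h_t(x)\le(\log n)^C$ at all these points, and $\operatorname{Var}h_t(x)\ge C^{-1}\log n$ at all but a fraction $o(1)$ of them.

The upper bound is local, and it survives the formation of shocks elsewhere. A *characteristic* is a segment $\{(y-t\nabla v(\nabla u(y,0)),t):0\le t\le T\}$.

**Theorem 2.** Let $u$ be a $C^2$ solution of (2), with $\nabla u\in\triangle$, in a neighbourhood $U\subset\mathbb R^2\times[0,T]$ of one of its characteristics. There are $\delta,C>0$ and a smaller neighbourhood $U'$ with the following property. For large $n$, with probability at least $1-e^{-(\log n)^2}$, *every* trajectory on $\mathbb Z^2$ with $|h-u_n|\le\delta n$ on $nU$ satisfies
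$$\sup_{nU'}|h-u_n|\le\sup_{nU\cap\{t=0\}}|h-u_n|+(\log n)^C.$$

For example, let $u_0$ be Lipschitz with gradient in a compact subset of $\triangle$, and start the process on $\mathbb Z^2$ from $\lfloor nu_0(\cdot/n)\rfloor$. By [LT], the rescaled height converges locally uniformly to the viscosity solution $u$. Theorem 2 then gives $|h-u_n|\le(\log n)^C$, with probability tending to one, around every characteristic near which $u$ is $C^2$.

For the last result, fix $\rho\in\triangle$, $b=\nabla v(\rho)$, and a smooth $f\ne0$ supported in $[-1,1]^2$. The variable
$$\mathcal Y_y(h)=\ell^{-1}\sum_xf\big((x+y)/\ell\big)\big(h(x+e_1)-h(x)-\rho_1\big)$$
is a fluctuation mode of wavelength $\ell$, of order one under $\mu_\rho$.

**Theorem 3.** Consider the $L$-periodic model started from the stationary measure $\mu^L$ of Section 2, which converges to $\mu_\rho$. For $\ell$ large, and $L$ large depending on $\ell$,
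$$\mathbb E\big(\mathcal Y_{tb}(h_t)-\mathcal Y_0(h_0)\big)^2\le(\log\ell)^C\,t/\ell^2\qquad(1\le t\le\ell^2),$$
$$\int_0^{\ell^4}\sup_{y\in\mathbb Z^2}\big(\mathbb E[\mathcal Y_0(h_0)\mathcal Y_y(h_t)]\big)^2\,dt\le\ell^2(\log\ell)^C.$$

Thus a mode travels unchanged along the characteristic until time $\ell^2/\mathrm{polylog}\,\ell$. It is decorrelated in every frame outside a set of times of measure $\ell^2\,\mathrm{polylog}\,\ell$ in $[0,\ell^4]$. In this sense $z=2$.

I do not obtain the sharp powers of the logarithm, a one-point central limit theorem, or estimates at shocks. The proofs concern the Borodin–Ferrari model only.

### 1.4 Method

Like [R, Z, L], we compare the process with barriers. Planar barriers are accurate to $O(1)$ only within distance $\sqrt n$, so finite speed of propagation makes them useful only for time $\sqrt n$. We build curved barriers of width $\sqrt n$ that last for time $n/\mathrm{polylog}\,n$. They are rare bumps of the *stationary* process.

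To show that these bumps persist, we prove a nearly sharp estimate on the inverse Kasteleyn matrix under rough boundary conditions (Section 3). We combine it with Wilson's spectral gap argument [Wi] and a multiscale decomposition in the spirit of Gonçalves and Jara [GJ] (Section 4). Sections 5 and 6 deduce Theorems 1 and 2.

## 2. Dimer estimates

**Conventions.** The slope $\rho$ ranges over a compact subset of $\triangle$, and constants are uniform over it. We write $\mu=\mu_\rho$, $v=v(\rho)$, $b=\nabla v(\rho)$ and $B_r=[-r,r]^2\cap\mathbb Z^2$.

The parameter $\ell$ is large, all radii are at most $\ell^3$, and
$$\Lambda=(\log\ell)^A$$
for an arbitrary fixed $A\ge2$. Constants may depend on $A$. An event is *negligible* if its probability is at most $e^{-c\Lambda}$. A union of $\ell^C$ negligible events is negligible. We call $h$ *flat* on a set if the oscillation of $h(x)-\rho\cdot x$ there is at most $\Lambda^3$.

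### 2.1 Kasteleyn theory

Call the triangle $\{x,x+e_1,x+e_3\}$ *white $x$*, and the triangle $\{x,x+e_2,x+e_3\}$ *black $x$*. White $x$ is adjacent to black $x+d_j$, where $d_0=0$, $d_1=-e_2$, $d_2=e_1$. Gradients of height functions correspond to perfect matchings of this honeycomb graph. The three dimers at white $x$ have indicators
$$\eta_0(x)=1-h(x+e_3)+h(x),\quad\eta_1(x)=h(x+e_1)-h(x),\quad\eta_2(x)=h(x+e_3)-h(x+e_1).$$

Put $\rho_0=1-\rho_1-\rho_2$, $a_j=\sin\pi\rho_j$ and $(\kappa_0,\kappa_1,\kappa_2)=(a_0,-a_1,-a_2)$. Give dimers of type $j$ the weight $a_j$. Differentiating (2) gives $b=(a_2^2,a_1^2)/a_0^2$.

The Kasteleyn operator $Kf(x)=\sum_j\kappa_jf(x+d_j)$ has symbol $P(k)=a_0-a_1e^{-ik_2}-a_2e^{ik_1}$. Its only zeros are $\pm\theta$, where $\theta=\pi\rho$, and its real differential there is invertible. Set
$$G(x,y)=G(x-y)=\int_{[-\pi,\pi]^2}\frac{e^{ik\cdot(x-y)}}{P(k)}\frac{dk}{4\pi^2}.$$

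We use two standard facts.

**(F1)** [K1, KOS] The weighted measure on $L$-periodic matchings converges locally to $\mu$ as $L\to\infty$. For distinct edges,
$$\mu\Big(\prod_p\eta_{j_p}(y_p)\Big)=\det\big[\kappa_{j_p}G(y_p+d_{j_p},y_q)\big]_{p,q},\qquad\mu(\eta_j)=\rho_j. \tag{3}$$

**(F2)** [K1, K2] Let $\xi$ be the heights on $B_{r+1}\setminus B_r$, modulo constants. Given the heights outside $B_r$, the law inside is the uniform measure $\mu^\xi$. It is the dimer measure on the finite graph left to be matched, and it satisfies (3) with $G$ replaced by the inverse $G_\xi$ of $K$ on that graph. Let $Z_\xi$ be the partition function, and $Z_\xi(x,y)$ the one with black $x$ and white $y$ removed. Then $|G_\xi(x,y)|\le Z_\xi(x,y)/Z_\xi$, with equality if these two vertices lie on a common face.

**Lemma 2.1.** If $x_0\in\mathbb R^2$ and $|x_0|\ge C$, there is an entire function $g$ on $\mathbb C^2$ with $|g|\le C/|x_0|$ on the polydisc $|x-x_0|\le c|x_0|$, such that
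$$G(x)=2\operatorname{Re}\big(e^{i\theta\cdot x}g(x)\big)+O(e^{-c|x_0|})$$
at the lattice points of this polydisc. In particular $|G(x)|\le C/(1+|x|)$. Also, $G(d_1+d_2)=-1/\pi$.

*Proof.* Write $x=(p,-q)$ and $\omega(k)=(a_0-a_2e^{ik})/a_1$. Integrating out $k_2$ by residues gives
$$G(x)=\mp\frac1{2\pi a_1}\int e^{ipk}\omega(k)^{q-1}dk.$$
For $q\ge1$ the sign is minus and the arc is $|k|\le\theta_1$. For $q\le0$ the sign is plus and the arc is the complementary one. Taking $p=q=1$ gives $-1/\pi$.

By symmetry, assume $|q|\ge|p|$ at $x_0$. At distance $s$ from the endpoints of the arc, the integrand is $O(e^{-cs|q|})$. So we may keep only two short conjugate arcs at the endpoints. The arc at $\theta_1$ contributes $e^{i\theta\cdot x}g(x)$, where $g$ is an integral of $e^{ip(k-\theta_1)}(\omega(k)/\omega(\theta_1))^q$ against a bounded function. This is entire in $(p,q)$. The bound $O(e^{-cs|x_0|})$ persists when the imaginary parts of $p,q$ are at most a small multiple of $|x_0|$. Integrate in $s$. ∎

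**Lemma 2.2.** (a) For large $L$, under the weighted $L$-periodic measure, the probability that $k\le L$ given consecutive edges of a diagonal line carry no particle is at most $Ce^{-ck}$.

(b) For $x,y\in B_{r-1}$, we have $\mu[Z_\xi(x,y)/Z_\xi]\le C$.

*Proof.* Divide all weights by $a_0$. Use the transfer matrix $\mathsf T$ between diagonal lines, whose state is the set $S\subset\mathbb Z/L\mathbb Z$ of edges without a particle. From one line to the next, each element of $S$ stays or advances by one.

Let $U_\pm$ be the cyclic shift with wrap-around entry $\pm1$, and let $M_\pm=(a_1+a_2U_\pm)/a_0$. On states of size $k$, the matrix $\mathsf T$ is the exterior power $\wedge^kM_\pm$, with sign $(-1)^{k-1}$. In particular $\mathsf T$ is normal. The partition function is $Z=\operatorname{Tr}\mathsf T^L$.

For either sign, the entries of $\wedge^kM_\pm$ are bounded in modulus by those of $\mathsf T$. Hence $Z\ge|\det(1+e^{i\phi}M_\pm^L)|$ for every real $\phi$. Averaging the logarithm over $\phi$ gives $Z\ge\prod_\lambda\max(1,|\lambda|)^L$, over the eigenvalues of $M_\pm$. These eigenvalues are equally spaced on a circle that crosses the unit circle transversally. Therefore
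$$\operatorname{Tr}|\mathsf T|^L\le\sum_\pm\det(1+|M_\pm|^L)\le CZ. \tag{4}$$

Removing a black and a white vertex inserts two operators of norm at most one into the trace. By Hölder's inequality and (4), the resulting partition function is at most $CZ$. Summing over configurations outside $B_r$ proves (b) on the torus. The quantity in (b) is a local function, so we may let $L\to\infty$.

For (a), normality gives $\mathsf T^L(S,S)\le|\mathsf T|^L(S,S)$. Summing over the sets $S$ that contain a given set $I$, and using (4), bounds the probability by $C\sum_\pm\det(Q_\pm)_{I,I}$, where $Q_\pm=|M_\pm|^L(1+|M_\pm|^L)^{-1}$. These matrices are positive semidefinite, with constant diagonal at most $1-c$. Apply Hadamard's inequality. ∎

Let $\mu^L$ be the weighted periodic measure conditioned to have a particle. By (a), it still converges locally to $\mu$.

### 2.2 Concentration and bumps

The next proof uses Kenyon's method of computing moments along disjoint paths [K2].

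**Lemma 2.3.** Suppose that $\nu$ satisfies a determinantal formula as in (3), with kernel bounded by $C/(1+|x-y|)$ on $B_{10r}$. Then $\operatorname{osc}_{B_r}(h-\nu(h))\le\Lambda^3/2$ outside a negligible event.

*Proof.* Let $Y$ be the centred height difference between $x,x'\in B_r$. We show that $\|Y\|_k\le Ck^2\sqrt{\log\ell}$ for even $k$. We may assume $|x-x'|\ge Ck$.

Join $x$ to $x'$ by $k$ two-segment paths, through points spaced $|x-x'|/k$ apart on the perpendicular bisector. Approximate them by lattice paths, and delete the parts within $Ck$ of $x$ and $x'$. Points on different paths, at distances $s,s'$ from $\{x,x'\}$, are then at least $c(s+s')/k$ apart. So the kernel between two paths has squared Hilbert–Schmidt norm at most $Ck^2\log\ell$.

Let $Y_p$ be the centred increment along path $p$. Centring removes the diagonal of the determinant in (3). Bounding each cycle by the product of Hilbert–Schmidt norms gives
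$$|\nu(Y_1\cdots Y_k)|\le k!\,(Ck^2\log\ell)^{k/2}.$$
Since $|Y-Y_p|\le Ck$, we have $Y_1\cdots Y_k\ge(Y/2)^k-(Ck)^k$ pointwise. This proves the moment bound. Take $k\approx\Lambda$, and use Markov's inequality and a union bound. ∎

Call $F\in C^2(\mathbb R^2)$ *admissible* if it is supported in $[-2\ell,2\ell]^2$, satisfies $|\partial^\alpha F|\le\ell^{-2-k}$ for derivatives of order $k\le2$, and its *mass* $\sum_{x\in\mathbb Z^2}F(x+y)$ does not depend on $y\in\mathbb R^2$.

Fix a smooth $\Phi:\mathbb R^2\to[0,1]$, supported in $[-1,1]^2$ and equal to $1$ on $[-\frac12,\frac12]^2$. Put $H=\lceil\Lambda^4\rceil$. For a sign and $x_0\in\mathbb R^2$, let
$$\varphi(x)=\rho\cdot x\pm H\Phi\big((x-x_0)/\ell\big),\qquad\mathcal A=\Big\{\operatorname*{osc}_{|x-x_0|\le5\ell}(h-\varphi)\le\Lambda^3\Big\},$$
$$X=\sum_{x,j}\log\frac{a_j(\nabla\varphi(x))}{a_j(\rho)}\,\big(\eta_j(x)-\rho_j\big).$$
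Summation by parts gives $X=\sum_xF(x-x_0)(h(x)-\rho\cdot x)$, where $F/(CH)$ is admissible, has mass zero, and does not depend on $x_0$. In particular,
$$|X|\le CH^2\ \text{ on }\mathcal A,\qquad\mu(e^X)\ge1. \tag{5}$$

**Lemma 2.4.** The event $\mathcal A^c$ is negligible under $\nu=e^X\mu/\mu(e^X)$.

*Proof.* Let $K'$ be the operator with coefficients $\kappa_j(\nabla\varphi(x))$ at white $x$. We invert it by freezing coefficients. Put $\varepsilon=H/\ell^2$.

Choose a smooth real function $\chi$ on the Fourier torus with $\chi(k)+\chi(-k)=1$ and $\chi=1$ near $\theta$. For slopes $\rho'$ near $\rho$, let $g_{\rho'}$ be the inverse Fourier transform of $(\chi/P_{\rho'})(\pi\rho'+k)$. This symbol and its $\rho'$-gradient have $m$-th derivatives in $k$ of size $O(|k|^{-1-m})$. A dyadic decomposition gives
$$|g_{\rho'}(x)|+|\nabla_{\rho'}g_{\rho'}(x)|\le C/(1+|x|).$$
Moreover $G_{\rho'}(x)=2\operatorname{Re}(e^{i\pi\rho'\cdot x}g_{\rho'}(x))$. Define
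$$\tilde G(x,y)=2\operatorname{Re}\big(e^{i\pi(\varphi(x)-\varphi(y))}g_{\nabla\varphi(x)}(x-y)\big).$$
Taylor expansion at $x$ gives
$$K'\tilde G(x,y)=2\operatorname{Re}\big(e^{i\pi[\varphi(x)-\varphi(y)-\nabla\varphi(x)\cdot(x-y)]}\check\chi(x-y)\big)+O\Big(\frac{\varepsilon\mathbf 1_{|x-x_0|\le2\ell}}{1+|x-y|}\Big).$$
The phase is $O(\varepsilon|x-y|^2)$. The inverse Fourier transform $\check\chi$ decays rapidly, and $2\operatorname{Re}\check\chi=\delta_0$. Thus $K'\tilde G=I+\mathcal E$, where the absolute column sums of $\mathcal E$ are $O(\varepsilon\ell)=o(1)$, and the entries of $\tilde G\mathcal E$ are $O(\varepsilon\log\ell)$. Hence
$$G':=\tilde G(I+\mathcal E)^{-1}=\tilde G+O(\varepsilon\log\ell)\quad\text{entrywise}.$$
This is a right inverse of $K'$ whose columns vanish at infinity.

The matrix $V=K'-K$ is finitely supported. By (3), $\det(I+VG)$ is a positive multiple of $\mu(e^X)$, and $\nu$ is determinantal with inverse Kasteleyn matrix $(I+GV)^{-1}G$. A solution of $Kf=0$ that vanishes at infinity has Fourier transform supported at $\pm\theta$, so it is zero. Consequently $G'=G-GVG'$, and $G'$ is this inverse Kasteleyn matrix.

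So Lemma 2.3 applies to $\nu$ on boxes of radius $O(\ell)$. Also, the edge probabilities of $\nu$ at $y$ are those of slope $\nabla\varphi(y)$, up to $O(\varepsilon\log\ell)$. Summing along paths, $\nu(h)-\varphi$ has oscillation $O(\varepsilon\ell\log\ell)=o(1)$ on the box. ∎

## 3. A local law under rough boundary conditions

Call a boundary condition $\xi$ for $B_r$ *good* if
$$|G_\xi(x,y)|\le e^\Lambda\ \text{ for }x,y\in B_{r-1},\qquad\mu^\xi(h\text{ is not flat on }B_{r+1})\le r^{-4}.$$
By Lemmas 2.2 and 2.3 and Markov's inequality, **the event that $\xi$ is not good is negligible under $\mu$.**

**Proposition 3.1.** There is $C_1$ with the following property. Let $r\ge\Lambda^{2C_1}$, let $\xi$ be good, and put $R=G_\xi-G$. For $|x|,|y|\le r\Lambda^{-C_1}$,
$$|R(x,y)|\le\frac{\Lambda^C}r,\qquad\big|a_0R(x,y)-a_1R(x-d_1,y)-a_2R(x-d_2,y)\big|\le\frac{\Lambda^C}{r^2}.$$

The idea is that flatness controls the products $G_\xi(x,y)G_\xi(y,x)$, which are covariances. One of the two factors must then be small, and analyticity spreads this smallness from half of the pairs to all of them.

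*Proof.* **Step 1: analytic amplitudes.** Let $\hat R$ be $R$ restricted to $B_{r/2}\times B_{r/2}$ and extended by zero. Then $\hat R=G(K\hat RK)G$. Since $KR=RK=0$ in the interior, $K\hat RK$ is supported where both variables are within $O(1)$ of the boundary of $B_{r/2}$. It has $O(r^2)$ nonzero entries, each $O(e^\Lambda)$. By Lemma 2.1, for $|x|,|y|\le cr$,
$$R(x,y)=\sum_{\sigma,\tau=\pm1}e^{i\theta\cdot(\sigma x-\tau y)}R_{\sigma\tau}(x,y)+O(e^{-cr}). \tag{6}$$
The amplitudes $R_{\sigma\tau}$ are holomorphic and $O(e^\Lambda)$ on the polydisc of radius $cr$ in $\mathbb C^4$. At real points, $R_{-\sigma,-\tau}=\overline{R_{\sigma\tau}}$.

Let $N(s)$ be the larger of $\Lambda^6$ and $s\max_{\sigma,\tau}\sup|R_{\sigma\tau}|$, with the supremum over the polydisc of radius $s$. We shall find a constant $\delta\in(0,\frac12)$ such that
$$N(\delta s)\le\max\big(\Lambda^6,\ CN(s)^{11/12}\big)\qquad\text{for }\Lambda^3\le s\le cr. \tag{7}$$

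**Step 2: products of amplitudes.** Write $N=N(s)$. Let $Q,Q'$ be lattice squares of side $c_0\delta s$ centred at $\pm\delta se_1/2$. The small constant $c_0$ depends only on Lemma 2.1. Other constants in this step may depend on $\delta$.

Near $Q\times Q'$ and $Q'\times Q$, Lemma 2.1 shows that $G_\xi$ has an expansion like (6), with error $O(e^{-cs})$ and amplitudes $G_{\sigma\tau}=R_{\sigma\tau}+O(1/s)$. These are holomorphic and $O(N/s)$ on a complex $cs$-neighbourhood. We claim that
$$\Pi_{\sigma\tau}:=G_{\sigma\tau}(x,y)\,G_{\tau\sigma}(y,x)=O(N^{5/3}/s^2)\qquad\text{on }Q\times Q'. \tag{8}$$
By (F2), up to $O(e^{-cs})$,
$$-\frac{\operatorname{Cov}_{\mu^\xi}(\eta_j(x),\eta_k(y))}{\kappa_j\kappa_k}=\sum_{\sigma,\tau,\sigma',\tau'}e^{i\theta\cdot[(\sigma-\sigma')x+(\tau'-\tau)y+\sigma d_j+\tau'd_k]}\,G_{\sigma\tau}(x+d_j,y)\,G_{\tau'\sigma'}(y+d_k,x). \tag{9}$$
Each product of amplitudes is $O(N^2/s^2)$ and has gradient $O(N^2/s^3)$.

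*Suppose first that $N\le s^{3/2}$.* Take $j,k\in\{1,2\}$ and $m=\lceil sN^{-1/3}\rceil$. Average (9) over the points $(x+pe_j,y+qe_k)$ with $0\le p,q<m$. The left side becomes $m^{-2}$ times a multiple of a covariance of height differences. Since $\xi$ is good, it is $O(\Lambda^6/m^2)$.

On the right, $e^{2i\theta_1}$ and $e^{2i\theta_2}$ are bounded away from $1$, so oscillating phases average to $O(1/m)$. Therefore
$$s^2\Big|\sum_{\sigma,\tau}e^{i\theta\cdot(\sigma d_j+\tau d_k)}\Pi_{\sigma\tau}\Big|\le C\Big(\frac{\Lambda^6s^2}{m^2}+\frac{N^2m}s+\frac{N^2}m\Big)\le CN^{5/3}.$$
The $2\times2$ matrix $(e^{i\sigma\theta\cdot d_j})_{j,\sigma}$ has determinant of modulus $2a_0$. Inverting it in both indices gives (8).

*Suppose now that $N>s^{3/2}$.* Take $j=k=0$, and use only that the left side of (9) is bounded. The nine frequencies $\{0,\pm2\theta\}^2$ are distinct modulo $2\pi$, since $4\theta\equiv0$ would force $\rho_1=\rho_2=\frac12$. A single term has frequency $(2\sigma\theta,-2\tau\theta)$, and its modulus is $|\Pi_{\sigma\tau}|$.

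Choose a polynomial $\mathsf q$ in the lattice shifts, of bounded degree and with bounded coefficients, whose multiplier is $1$ at this frequency and $0$ at the other eight. Put
$$\mathsf q_D=\sum_{p=D}^{2D-1}\binom{2D-1}p\mathsf q^p(1-\mathsf q)^{2D-1-p}.$$
Then $\mathsf q^D$ divides $\mathsf q_D$, and $(1-\mathsf q)^D$ divides $1-\mathsf q_D$. The absolute coefficient sums of $\mathsf q_D$ and of both quotients are at most $C^D$. Each factor that vanishes at a frequency acts as a finite difference on the corresponding amplitude. Applying $\mathsf q_D$ to (9), and using Cauchy's estimates, gives
$$|\Pi_{\sigma\tau}|\le C^D+(CD/s)^DN^2/s^2.$$
Take $D=\lceil4\log N/\log s\rceil=O(\Lambda)$. Then $CD\le\sqrt s$ and $C^D\le CN^{1/3}$. Since $s^2\le N^{4/3}$, we again obtain (8).

**Step 3: propagation of smallness.** By (8) and conjugation symmetry, for every $\sigma,\tau$ and $(x,y)\in Q\times Q'$,
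$$\min\big(|R_{\sigma\tau}(x,y)|,|R_{\sigma\tau}(y,x)|\big)\le CN^{5/6}/s.$$
Thus $|R_{\sigma\tau}|\le CN^{5/6}/s$ on a fraction $\alpha>0$ of the lattice points of $[-\delta s,\delta s]^4$, where $\alpha$ does not depend on $\delta$.

We use a discrete Remez inequality. If a polynomial of degree $D=o(s)$ is bounded by $1$ on such a set, then it is bounded by $C_0^D$ on the polydisc of radius $\delta s$, where $C_0=C_0(\alpha)\ge2$. In one variable, choose $D+1$ points of the set with spacing at least $c\alpha\delta s/D$, and use Lagrange interpolation. In several variables, use induction: a fraction $\alpha/2$ of the coordinate lines in a given direction meet the set in a fraction at least $\alpha/2$ of their points.

Fix $\delta=C_0^{-2}$, and let $D$ be the least integer with $\delta^D\le N^{-1/6}$. On the polydisc of radius $\delta s$, the function $R_{\sigma\tau}$ differs from its Taylor polynomial of degree $D$ by at most $2\delta^DN/s$. Hence, on this polydisc,
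$$s|R_{\sigma\tau}|\le C\,C_0^DN^{5/6}\le CN^{11/12}.$$
This proves (7).

**Step 4: iteration.** Initially $\log N=O(\Lambda)$. After $O(\log\Lambda)$ applications of (7), we reach a scale $s\ge r\Lambda^{-C}$ with $N(s)=\Lambda^6$. If $C_1$ is large, all the scales used exceed $\Lambda^3$. On the polydisc of radius $s/2$, the amplitudes are therefore $O(\Lambda^C/r)$, with gradients $O(\Lambda^C/r^2)$. Both assertions follow from (6), since the difference operator in the statement annihilates $e^{\pm i\theta\cdot x}$. ∎

We now apply this to the growth rate. Call $x$ *open* if $h(x+e_1)=h(x+e_2)=h(x)+1$. By (1), the clock at $x+ke_3$ raises $h(x)$ exactly when $x,x+e_3,\dots,x+ke_3$ are all open. Put $J=\lceil\Lambda^4\rceil$, and let $c_x$ be the number of such $k$ with $0\le k<J$. Define
$$w_x=c_x-v-b_1\big(\eta_1(x-e_1)-\rho_1\big)-b_2\big(\eta_2(x-e_1)-\rho_2\big).$$
This is the truncated growth rate minus its linearization.

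**Proposition 3.2.** If $r\ge\Lambda^C$ and $\xi$ is good, then $|\mu^\xi(w_0)|\le\Lambda^C/r^2$.

*Proof.* We first prove a finite-volume form of the speed identity of [BF, CF]:
$$\mu^\xi(c_0)=\frac{a_1a_2}{a_0}\,|G_\xi(-e_2,-e_1)|+O(r^{-3}). \tag{10}$$
Black $-e_2$ and white $-e_1$ lie on the face around the origin. Consider a matching with these two vertices removed. Either white $0$ is matched to black $0$, which is a particle, or white $0$ is matched to black $e_1$ and black $0$ to white $e_2$. In the second case the same alternative recurs at $e_3$.

So if the first particle ahead of the origin is on $(ke_3,(k+1)e_3)$, with $k\le r$, then $2k+1$ dimers are forced. Replace them by the $2k+2$ dimers that make $0,e_3,\dots,ke_3$ open. This is a bijection onto the perfect matchings in which these sites are open, and it multiplies the weight by $a_1a_2/a_0$. The terms $k<J$ give $\mu^\xi(c_0)$.

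There is a reflected construction that uses the first particle behind the origin. At least one of the two constructions applies. Indeed, the number of particles on the $2r+2$ edges of the main diagonal touching $B_r$ equals the excess of white over black vertices below the diagonal, and removing black $-e_2$ raises that excess by one.

The matchings not yet counted are thus mapped, at most $(2r+2)$-to-one, to perfect matchings with $J$ consecutive diagonal edges free of particles. These are not flat. This proves (10).

Put $y=-e_1$ and $x=-e_2=y+d_1+d_2$. By Proposition 3.1, $G_\xi(x,y)=-1/\pi+R(x,y)<0$. Also $\mu^\xi(\eta_j(y))-\rho_j=-a_jR(y+d_j,y)$ for $j=1,2$. Substituting $v=a_1a_2/(\pi a_0)$ and $b=(a_2^2,a_1^2)/a_0^2$ gives
$$\mu^\xi(w_0)=-\frac{a_1a_2}{a_0^2}\big[a_0R(x,y)-a_1R(x-d_1,y)-a_2R(x-d_2,y)\big]+O(r^{-3}).$$
Apply Proposition 3.1. ∎

## 4. Transport of fluctuations

We work on the torus with the measure $\mu^L$, taking $L$ large after all other parameters. Estimates on local functions then transfer from $\mu$ to $\mu^L$.

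We recall why $\mu^L$ is stationary [T1]. Moves preserve the weight of a configuration. The total exit rate from $h$ is $\sum_z[\min(h(z+e_1),h(z+e_2))-h(z)]$. Counting backward particle moves, the total entrance rate is $\sum_z[h(z+e_3)-\max(h(z+e_1),h(z+e_2))]$. Their difference telescopes to zero.

Let $h^z$ be the result of (1). For a box $B$, put
$$\mathcal D_B(g)=\tfrac12\sum_{z\in B}\mu^L\big[(g(h^z)-g(h))^2\big].$$
The sum over the whole torus is the Dirichlet form $\mathcal D(g)$. Let $E_B$ denote conditional expectation given the gradients outside $B$.

**Lemma 4.1.** If $B$ has radius $r<L/4$, then $\|g-E_Bg\|_2\le Cr\,\mathcal D_B(g)^{1/2}$.

*Proof.* This is Wilson's argument [Wi]. Fix the heights outside $B$. This confines each particle to a fixed interval. Consider the auxiliary reversible chain in which each particle is resampled uniformly among its allowed positions at rate one. Its jump rates are at most one, so its Dirichlet form, averaged over the exterior, is at most $2\mathcal D_B$.

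Couple two ordered configurations monotonically. Let $S_p$ be the expected sum of the differences between their particle positions on line $p$. A particle drifts towards the midpoint of its allowed range.

Between two consecutive particles of line $p$ lies one particle of each adjacent line. The minimum of these two bounds the first particle from above, and their maximum bounds the second from below. The minimum and maximum add up to the sum of the two positions. Truncating the ranges by fixed intervals can only reduce the differences between the two configurations. Hence
$$S_p'\le\tfrac12(S_{p-1}+S_{p+1})-S_p.$$
Since $S_p=0$ outside $4r+1$ consecutive lines, all $S_p$ decay exponentially at rate at least $1-\cos(\pi/(4r+2))\ge c/r^2$. Applied to the highest and lowest configurations, this bounds the spectral gap below by $c/r^2$. ∎

Write $\bar h_t(x)=h_t(x)-\rho\cdot x-vt$.

**Proposition 4.2.** Let $F$ be admissible, $1\le t\le\ell^2$, and $Y_s=\sum_xF(x+sb)\bar h_s(x)$. In the stationary process,
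$$|Y_t-Y_0|\le\Lambda^C\sqrt t/\ell$$
outside a negligible event.

*Proof.* Put $F_s=F(\cdot+sb)$. By Lemma 2.2(a), the expected number of times that a site in the support of $F_s$ is raised by a clock at distance at least $J$ is at most $C\ell^4e^{-cJ}$. Outside this negligible event, summation by parts gives
$$Y_t-Y_0=\mathcal M_t+\int_0^t\sum_xF_s(x)w_x(h_s)\,ds+\int_0^t\sum_x\epsilon_s(x)\bar h_s(x)\,ds. \tag{11}$$
Here $\mathcal M$ is the compensated sum of the raises caused by clocks at distance less than $J$, and
$$\epsilon_s(x)=b\cdot\nabla F_s(x)+b_1\big(F_s(x)-F_s(x+e_1)\big)+b_2\big(F_s(x-e_2)-F_s(x)\big).$$

The martingale has jumps at most $J/\ell^2$, at total rate $O(\ell^2)$. So $\mathbb E\exp(\pm\ell\mathcal M_t/(J\sqrt t))\le C$, which gives the required bound for $\mathcal M_t$.

We have $\epsilon_s=O(\ell^{-4})$ and $\sum_x\epsilon_s(x)=0$. The last integrand in (11) is therefore always bounded, and it is $O(\Lambda^3/\ell^2)$ when $h_s$ is flat near the support of $F_s$. By stationarity, Lemma 2.3 and Markov's inequality, the last integral is $O(\Lambda^3t/\ell^2)$ outside a negligible event.

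For the middle term, take dyadic radii $r_1<\dots<r_m$, from $r_1=\lceil\Lambda^C\rceil$ to $r_m\in[\ell,2\ell)$. Let $E_k=E_{B_{r_k}}$. Set $W_0=w_0$. For $k\ge1$, let $W_k$ equal $E_kw_0$ if the boundary condition of $B_{r_k}$ is good, and zero otherwise. Put $\psi_k=W_{k-1}-E_kW_{k-1}$. By Proposition 3.2,
$$E_k\psi_k=0,\qquad\|\psi_k\|_\infty\le\Lambda^C/r_k^2,\qquad w_0=\sum_k\psi_k+W_m+\sum_k(E_kW_{k-1}-W_k).$$
The last sum has $L^1$ norm at most $e^{-c\Lambda}$, and $|W_m|\le\Lambda^C/\ell^2$. Their translates contribute $O(\Lambda^Ct/\ell^2)$ to (11), outside a negligible event.

It remains to integrate $V_s=\sum_{k,x}F_s(x)\psi_{k,x}$, where $\psi_{k,x}$ is $\psi_k$ translated to $x$. Let $\|g\|_2=1$ and $B=x+B_{r_k}$. Lemma 4.1 gives
$$|\mu^L(\psi_{k,x}g^2)|=\big|\mu^L\big(\psi_{k,x}(g^2-(E_Bg)^2)\big)\big|\le\Lambda^Cr_k^{-1}\,\mathcal D_B(g)^{1/2}.$$
Now $\sum_xF_s(x)^2\le C\ell^{-2}$ and $\sum_x\mathcal D_{x+B_r}\le Cr^2\mathcal D$. By Cauchy–Schwarz and summation over the $O(\log\ell)$ scales,
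$$|\mu^L(V_sg^2)|\le\Lambda^C\ell^{-1}\mathcal D(g)^{1/2}.$$
The Feynman–Kac inequality [KL, Appendix 1, §7], which needs stationarity but not reversibility, yields for real $\gamma$
$$\log\mathbb E\exp\Big(\gamma\int_0^tV_s(h_s)ds\Big)\le\int_0^t\sup_{\|g\|_2=1}\big\{\gamma\mu^L(V_sg^2)-\mathcal D(g)\big\}ds\le\frac{\gamma^2\Lambda^Ct}{\ell^2}.$$
Take $\gamma=\pm\ell/\sqrt t$ and apply Markov's inequality. ∎

**Proof of Theorem 3.** After summation by parts, $\mathcal Y_{tb}(h_t)$ is a constant multiple of a variable $Y_t$ as above. Since $|\mathcal Y_y|\le C\ell$, Proposition 4.2 gives the first bound.

For the second, take dyadic radii $r_k$ from $\ell\Lambda^{C_1}$ to about $\ell^2$. Lemma 2.3 gives $\|\mathcal Y_0\|_2\le\Lambda^C$, and Proposition 3.1 gives $\|E_{B_{r_k}}\mathcal Y_0\|_2\le\Lambda^C\ell/r_k$. Telescope $\mathcal Y_0$ along these conditional expectations and apply Lemma 4.1 to each difference. For every $g$ and $y\in\mathbb Z^2$, this gives
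$$|\mu^L(\mathcal Y_{-y}\,g)|\le\Lambda^C\big(\ell\,\mathcal D(g)^{1/2}+\ell^{-1}\|g\|_2\big).$$
Take $g=P_t\mathcal Y_0$, where $P_t$ is the Markov semigroup. Square and integrate, using $\int_0^\infty\mathcal D(P_t\mathcal Y_0)dt\le\frac12\|\mathcal Y_0\|_2^2$. ∎

## 5. Barriers and the upper bound

In this section $\Lambda=(\log\ell)^3$, $H=\lceil\Lambda^4\rceil$, and $\tau=\lfloor\ell^2\Lambda^{-C_2}\rfloor$ for a large constant $C_2$. The *tube* is
$$\mathcal T=\{(x,t):0\le t\le\tau,\ |x+tb|\le4\ell\}.$$

**Proposition 5.1.** For either sign and large $L$, the $L$-periodic model has a random initial condition such that, outside a negligible event,
$$\big|\bar h_t(x)\mp H\Phi\big((x+tb)/\ell\big)\big|\le H/10\qquad\text{throughout }\mathcal T.$$

*Proof.* Let $X^t,\mathcal A_t,\nu_t$ be the objects of Lemma 2.4 with centre $x_0=-tb$, defined using $\mu^L$. Put $Z_t=\mu^L(e^{X^t})$, so that $Z_t\ge\frac12$. We view $\mathcal A_t$ as an event about $h_t$. Let $\mathbb P$ be the stationary law, normalized by $h_0(0)=\pm H$. The process started from $\nu_0$ has law
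$$\mathbb Q=Z_0^{-1}e^{X^0(h_0)}\,\mathbb P.$$

Choose $F\ge0$ of mass one, supported in $[-\ell/2,\ell/2]^2$, with $F/C$ admissible. For example, convolve a smooth probability density at scale $\ell$ with the indicator of the unit square. Let $Y_t$ be the corresponding variable.

Fix an integer $t\le\tau$, and let $\mathcal G_t$ be the event
$$|X^t(h_t)-X^0(h_0)|\le1,\qquad|Y_t-Y_0|\le1.$$
Apply Proposition 4.2 with $\Lambda^9$ in place of $\Lambda$. If $C_2$ is large, it gives $\mathbb P(\mathcal G_t^c)\le e^{-c\Lambda^9}$. By (5) and Lemma 2.4,
$$\tfrac12Z_t\le\mathbb E\big[e^{X^t(h_t)};\mathcal A_t\big]\le eZ_0+e^{CH^2-c\Lambda^9}.$$
Since $H^2=O(\Lambda^8)$, it follows that $Z_t\le CZ_0$. Therefore
$$\mathbb Q(\mathcal A_0\cap\mathcal G_t^c)\le2e^{CH^2-c\Lambda^9},\qquad\mathbb Q(\mathcal G_t\cap\mathcal A_t^c)\le e\,\frac{Z_t}{Z_0}\,\nu_t(\mathcal A_t^c)\le e^{-c\Lambda}.$$
Also $\mathbb Q(\mathcal A_0^c)\le e^{-c\Lambda}$. So all the events $\mathcal A_t$ and $\mathcal G_t$, for integers $t\le\tau$, hold outside a $\mathbb Q$-negligible event.

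On these events, the function in the statement has oscillation at most $\Lambda^3$ on $|x+tb|\le5\ell$. Its $F$-average is $Y_t\mp H=O(\Lambda^3)$. It is therefore $O(\Lambda^3)$ at integer times. Monotonicity of $h_t$ in $t$ extends this to all times. ∎

**Proposition 5.2.** Outside a negligible event determined by the clocks in $\mathcal T$, the following holds for every trajectory, every $m\in\mathbb R$ and every $t_*\le\tau$. Suppose that in $\mathcal T$,
$$\bar h_0\le m\qquad\text{and}\qquad\bar h_t\le m+H/2\quad(t\le t_*).$$
Then $\bar h_t(x)\le m+H/4$ for $t\le t_*$ and $|x+tb|\le\ell/2$. The same holds with $-\bar h$ in place of $\bar h$.

*Proof.* Take the periodic process of Proposition 5.1 with the downward bump. Drive it by the given clocks in $\mathcal T$ and their periodic copies, and by independent clocks elsewhere. By Fubini's theorem, we may fix all the auxiliary randomness and keep the failure event negligible. Add $\lceil m+11H/10\rceil$ to this process and call the result $h^+$.

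Then $h_0\le h_0^+$ on the base of the tube. Also $h_t\le h_t^+$ for $t\le t_*$ on the collar $\ell\le|x+tb|\le4\ell$. In the centre, $\bar h_t^+\le m+H/4$. So it suffices to show that the order is preserved in $\mathcal T$ up to time $t_*$.

Suppose it first fails at $(x,t)$. Then $|x+tb|<\ell$, we have $h_{t-}(x)=h^+_{t-}(x)$, and some clock $z=x+ke_3$ raises $h(x)$. For $0\le p\le\min(k,\ell)$,
$$h^+_{t-}(x+pe_3)\ge h_{t-}(x+pe_3)=h^+_{t-}(x)+p.$$
Since $\bar h^+$ has oscillation $O(H)$, this forces $k=O(H)$. Thus $z$ and its neighbours lie in the tube, and the same ring acts on $h^+$. Monotonicity of (1) gives $h_t(x)\le h_t^+(x)$, a contradiction.

For the lower bound, use the upward bump. A first violation is then caused by a jump of the barrier. That jump has length $O(H)$, so the same argument applies. ∎

**Proof of Theorem 1(a).** Take $\ell=\lfloor\sqrt n\rfloor$. Along a characteristic, $\nabla u$ is a constant $\rho$, and $u_n$ coincides with an affine function $\mathrm{const}+\rho\cdot x+v(\rho)t$. Within distance $5\ell$ of the rescaled characteristic, Taylor's formula gives
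$$u_n(x,t)=\mathrm{const}+\rho\cdot x+v(\rho)t+O(1). \tag{12}$$

The characteristics are the flow lines of the Lipschitz field $-\nabla v(\nabla u)$. So the rescaled characteristics that start from lattice sites pass within $O(1)$ of every space-time point. Around each of them, and for each time interval $[k\tau,(k+1)\tau]$, place a translate of the tube for the corresponding slope. Modulo periodicity there are polynomially many tubes. The clocks within each are independent, since $8\ell<n$. Hence Proposition 5.2 holds in all of them with probability at least $1-e^{-(\log n)^2}$.

Let $\Delta=h-u_n$ and $\Delta_0=\sup|\Delta(\cdot,0)|$. On this event, we show by induction that
$$\Delta\le\Delta_0+kH/3\qquad\text{up to time }\min(k\tau,nT).$$
Assume this for $k$. Suppose that $\Delta$ first reaches $\Delta_0+(k+1)H/3$ at $(x,t_*)$, with $t_*\le(k+1)\tau$. Up to and including time $t_*$, it exceeds this level by at most one.

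Choose a tube whose centre contains $(x,t_*)$, and absorb the constant in (12) into $m$. The hypotheses of Proposition 5.2 hold with $m=\Delta_0+kH/3+O(1)$. It gives
$$\Delta(x,t_*)\le\Delta_0+kH/3+H/4+O(1),$$
a contradiction. The lower bound is symmetric. Thus
$$|\Delta|\le\Delta_0+(nT/\tau+1)H\le\Delta_0+(\log n)^C.\qquad∎$$

**Proof of Theorem 2.** Let $y_*$ be the foot of the characteristic, and let $\|\cdot\|$ be the Euclidean norm. The map $y\mapsto y-t\nabla v(\nabla u(y,0))$ is locally the flow of a $C^1$ field. Its differential at $y_*$ is therefore invertible for all $t\le T$.

Choose $r$ small, then $\varepsilon$ small, and put $\psi(y)=(\|y-y_*\|-r)_+^3$. The method of characteristics gives $C^2$ solutions $u^\pm$ with initial data $u(\cdot,0)\pm\varepsilon\psi$. Each is defined on the region swept by its characteristics from $\|y-y_*\|\le4r$, and this region lies in $U$. Both coincide with $u$ on the region $U'$ swept from $\|y-y_*\|<r$.

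We have $\nabla u^\pm-\nabla u=O(\varepsilon)$. Along a characteristic of $u^\pm$,
$$\frac d{dt}(u^\pm-u)=v(\nabla u^\pm)-v(\nabla u)-\nabla v(\nabla u^\pm)\cdot(\nabla u^\pm-\nabla u)=O(\varepsilon^2).$$
Hence $\pm(u^\pm-u)\ge\delta:=\varepsilon r^3/2$ on the collar swept from $2r\le\|y-y_*\|\le4r$.

A trajectory satisfying the hypothesis therefore has $h\le u_n^+$ on the rescaled collar of $u^+$. Repeat the preceding induction for $h-u_n^+$, using tubes around the characteristics from $\|y-y_*\|\le3r$. A first violation cannot occur in the collar, and every other point is in the centre of a tube. Treat $u_n^--h$ in the same way, and restrict to $nU'$. ∎

## 6. Local equilibrium

**Proof of Theorem 1(b).** Put $\ell=r=\lfloor n^{1/5}\rfloor$ and $s=\lceil n^{1/40}\rceil$.

**Step 1: the law is locally Gibbs.** Let $f_t$ be the density of the gradients at time $t$ with respect to the uniform measure on $n$-periodic configurations with the given height periods. The proofs of stationarity and of Lemma 4.1 apply to this measure. The entropy production inequality [KL, Appendix 1, §9] bounds $\int_0^\infty\mathcal D(\sqrt{f_t})dt$ by the initial relative entropy, which is $O(n^2)$. For $B=x+B_r$,
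$$\|f_t-E_Bf_t\|_1\le4\|\sqrt{f_t}-E_B\sqrt{f_t}\|_2\le Cr\,\mathcal D_B(\sqrt{f_t})^{1/2}.$$
The average of the right side over $(x,t)$ is $O(r^2/\sqrt n)=o(1)$. So it is $o(1)$ at all but a fraction $o(1)$ of the points.

Fix such a point, translate $x$ to the origin, and let $\rho$ be the local slope. The law in $B_{r+1}$ is within $o(1)$ of a mixture of the measures $\mu^\xi$. Choose $A$ large. By part (a), this mixture is flat on $B_{r+1}$ with probability $1-o(1)$.

**Step 2: flat Gibbs measures are dominated by $\mu$.** We claim that for every $\xi$ and every event $\mathcal B$ determined by the gradients in $B_{r/2}$,
$$\mu^\xi\big(\mathcal B\cap\{\text{flat on }B_{r+1}\}\big)\le e^{CH^2}\mu(\mathcal B),\qquad H=\lceil\Lambda^4\rceil. \tag{13}$$
We use cluster swapping, as in Sheffield [S]. Take independent $h\sim\mu^\xi$ and $h'\sim\mu$, normalized so that $h'=h-\lfloor H/2\rfloor$ at a fixed site of $B_{r+1}\setminus B_r$. Exchange $h$ and $h'$ on each component of $\{h\ne h'\}$, in the triangular lattice, that is contained in $B_r$. This is an involution on pairs of height functions which fixes their values outside $B_r$. So it preserves the product measure.

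Let $\mathcal A$ be the event of Lemma 2.4 for the upward bump at the origin. By that lemma and (5), $\mu(\mathcal A)\ge e^{-CH^2}$. If $h$ is flat and $h'\in\mathcal A$, then $h'>h$ on $B_{r/2}$ and $h'<h$ on $B_{r+1}\setminus B_r$. Since $h'-h$ changes by at most one along an edge, the swap exchanges all of $B_{r/2}$. This proves (13).

Now let $\xi'$ be the boundary condition of $B_{r/4}$, and define goodness with $\Lambda^9$ in place of $\Lambda$. By (13), $\xi'$ is good with probability $1-o(1)$ under our mixture. It remains to show that $\mu^{\xi'}$ is within $o(1)$ of $\mu$ on $B_s$, uniformly over good $\xi'$.

**Step 3: comparison of determinants.** Sample a configuration from $\mu$. Let $\xi_0$ be its boundary condition for $B_{r/4}$, and let $\zeta$ be the set of its dimers covering the white vertices of $B_{s+1}$. Write $G_{\xi_0}|_\zeta$ for the submatrix on the vertices covered by $\zeta$. By (F2),
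$$\frac{\mu^{\xi'}(\zeta)}{\mu^{\xi_0}(\zeta)}=\det\Big(I+(G_{\xi_0}|_\zeta)^{-1}(G_{\xi'}-G_{\xi_0})|_\zeta\Big). \tag{14}$$

The matrix $(G_{\xi_0}|_\zeta)^{-1}$ is the Schur complement $K_{\zeta\zeta}-K_{\zeta\zeta^c}K_{\zeta^c\zeta^c}^{-1}K_{\zeta^c\zeta}$. By Cramer's rule, $|K_{\zeta^c\zeta^c}^{-1}(x,y)|$ is at most the ratio of the partition functions of $\zeta^c$ with and without $x,y$ removed. Its average over $\zeta$, given $\xi_0$, is thus at most $Z_{\xi_0}(x,y)/Z_{\xi_0}$.

By Lemma 2.2(b), the sum of the absolute entries of $(G_{\xi_0}|_\zeta)^{-1}$ has mean $O(s^4)$. With probability $1-o(1)$, this sum is at most $s^5$ and $\xi_0$ is good. By Proposition 3.1, the perturbation of the identity in (14) then has trace norm at most $s^7\Lambda^C/r=o(1)$. So the ratio is $1+o(1)$.

The total variation distance between $\mu^{\xi'}$ and $\mu$ on $B_s$ is at most the mean of the positive part of one minus this ratio. It is therefore $o(1)$. ∎

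**Proof of Theorem 1(c).** The increase $h_t(x)-h_0(x)$ is at most the total number of rings on the torus. So the exceptional event in (a) contributes $o(1)$ to the second moment of $h_t(x)-u_n(x,t)$. This gives the upper bound.

Under $\mu_\rho$, the increments along a horizontal line form a discrete sine process. A height difference at distance $d$ is asymptotically Gaussian, with variance $\pi^{-2}\log d$ [K2, So]. In a window where (b) holds, two sites on one row at distance at least $n^{1/80}$ therefore have a height difference of variance at least $c\log n$. They cannot both have variance below $(c/4)\log n$. So sites of smaller variance form a fraction $o(1)$ of that window. Averaging over the windows gives the lower bound. ∎
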